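\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bI}{\boldsymbol{I}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\re}{\operatorname{Re}}

\title{Selberg Integrals for All Simple Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mukhin and Varchenko conjectured that the integral of the master function of a simple Lie algebra is a product of $\Gamma$-functions whenever the corresponding space of singular vectors is one-dimensional. We prove this for every simple Lie algebra when one of the two modules is a generic Verma module and the other is any finite-dimensional irreducible module or generalized Verma module. The integration chain and the product are given explicitly. The proof is based on re-expanding one family of spin chain wave functions over another.
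\end{abstract}

\section{Introduction}

Selberg's integral~\cite{Selberg} extends the Euler beta integral to any number of variables. It is a basic tool in random matrix theory, in the theory of multivariate orthogonal polynomials and in conformal field theory, see the survey~\cite{FW}. In representation theory it belongs to the algebra $\mathfrak{sl}_2$. To a simple Lie algebra $\mathfrak g$, two highest weights $\lambda$, $\mu$ and simple roots $\alpha_{i_1},\dots,\alpha_{i_k}$ one attaches the master function
\begin{equation}\label{master}
\Phi(t)=\prod_{a=1}^k t_a^{-\gamma(\lambda,\alpha_{i_a})}(1-t_a)^{-\gamma(\mu,\alpha_{i_a})}\prod_{a<b}|t_a-t_b|^{\gamma(\alpha_{i_a},\alpha_{i_b})},
\end{equation}
which enters the integral solutions of the Knizhnik--Zamolodchikov equations~\cite{SV}. Suppose that the singular vectors of weight $\lambda+\mu-\sum_a\alpha_{i_a}$ in the tensor product of the two modules form a one-dimensional space. The conjecture of Mukhin and Varchenko~\cite{MV}, in the form stated in~\cite{FW,W1}, says that the integral of $\Phi\,\dd t$ over a suitable real domain is then a product of $\Gamma$-functions.

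The main known results concern type $A$, with $\lambda$ arbitrary and $\mu$ a multiple of the highest weight of the vector representation. They are due to Tarasov and Varchenko~\cite{TV3} for $\mathfrak{sl}_3$ and to Warnaar~\cite{W1} for $\mathfrak{sl}_n$. In these papers the domain is a real linear combination of ordered simplices. Further integrals of type $A$ were found in~\cite{ARW,W2}. Mimachi and Takamuki~\cite{MT} treated the vector representations of types $B$, $C$ and $D$, where each simple root occurs at most twice. We know of no earlier evaluation for general $\mathfrak g$ and $\mu$.

In this paper $\mathfrak g$ is any simple Lie algebra, the first module is a generic Verma module, and the second is any finite-dimensional irreducible module $L$. The space of singular vectors is then isomorphic to the weight space $L[\nu]$, $\nu=\mu-\sum_a\alpha_{i_a}$. We evaluate the integral whenever $\dim L[\nu]=1$. The answer, equation~\eqref{main}, is a product over the positive roots and is our main result. It extends to generalized Verma modules, and in that form it contains the integrals of~\cite{Selberg,TV3,W1}. The cases of the conjecture that it leaves open are listed in Section~\ref{sec:summary}.

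The method resembles that in the work of Derkachov, Manashov and Valinevich on Gustafson's integrals~\cite{DMV}. They take two systems of wave functions of a spin chain, compute the transition matrix between them by recursion in the length of the chain, and find a product of $\Gamma$-functions. Re-expanding one system over the other then gives an integral identity. We work with the variables in~\eqref{master} that belong to one simple root, with the remaining variables as the sites of the chain. Our two systems solve the same differential equations, and a uniqueness property of these equations takes the place of Hilbert space completeness. The re-expansion yields a functional equation for each simple reflection, and these equations determine the integral.

Several ingredients have earlier sources. Integration chains with coefficients in quantum group modules go back to~\cite{FWi,V} and were developed for real simplices in~\cite{KP}. The differential equations are those of degenerate fields in the Coulomb gas~\cite{DF}. Our transition matrix is a $\Gamma$-function version of the dynamical Weyl group operator of~\cite{EV,TV0}, which was introduced in connection with difference equations for Knizhnik--Zamolodchikov integrals. Those integrals contain an additional rational weight function. Weyl covariance of structure constants is also a familiar principle of Toda field theory~\cite{FL}. Related product formulas over roots are known at $\gamma=0$~\cite{Casbi,Nakada} and for certain $q$-series~\cite{DS}.

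Section~\ref{sec:setup} introduces the integrals and the wave functions. The transition matrix is computed in Section~\ref{sec:transition}, and the integrals are evaluated in Section~\ref{sec:identities}. Section~\ref{sec:summary} is a summary. The algebraic calculations are collected in Appendix~\ref{app}.

\section{Integrals and wave functions}\label{sec:setup}

We normalize the invariant form so that short roots have squared length $2$. For a root $\alpha$ and $P\in\mathfrak h^*$ we write
\[
P_\alpha=(P,\alpha),\qquad \gamma_\alpha=\gamma(\alpha,\alpha)/2,
\]
and we use $P_i$, $\gamma_i$ when $\alpha=\alpha_i$. The weight $\lambda$ is traded for the parameter $P$ defined by
\[
-\gamma(\lambda,\alpha_i)=P_i+\gamma_i-1 .
\]
A dominant integral weight $\mu$ is fixed, and $\mu_i=\langle\mu,\alpha_i^\vee\rangle$. In the proofs $\gamma>0$ is smaller than a constant depending only on $\mathfrak g$ and $\mu$, and $q=e^{\pi\ii\gamma}$ is transcendental. The final formulas extend to other $\gamma$ by analytic continuation.

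\subsection{Integration chain for a simple Lie algebra}

Let $U_q(\mathfrak g)$ be the quantum group with the usual generators $E_i$, $F_i$, $K_i^{\pm1}$, and let $U^-$ be the subalgebra generated by the $F_i$. From now on $L$ is the irreducible $U_q(\mathfrak g)$-module with highest weight $\mu$ and highest vector $v$. We use the following standard facts~\cite{Jantzen}. The module $L$ has the same weight multiplicities as its classical counterpart. It equals $U^-/\sum_iU^-F_i^{\mu_i+1}$. Finite-dimensional modules over each subalgebra $U_i=\langle E_i,F_i,K_i^{\pm1}\rangle$ are completely reducible.

For a word $\bi=(i_1,\dots,i_k)$ put $F_{\bi}=F_{i_k}\cdots F_{i_1}$ and
\begin{equation}\label{defI}
J_{\bi}(P)=\int_{1>t_1>\dots>t_k>0}\Phi(t)\,\dd t,\qquad
\bI(P)=\sum_{\bi}J_{\bi}(P)\,F_{\bi}v .
\end{equation}
We call $i_a$ the colour of $t_a$. The sum runs over the finitely many words with $F_{\bi}v\ne0$, and the empty word contributes $v$. The component of $\bI(P)$ in $L[\nu]$ is denoted by $\bI_\nu(P)$.

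Suppose that $\dim L[\nu]=1$ and that $F_{\bj}v$ spans this space. Then $F_{\bi}v=\epsilon_{\bi}F_{\bj}v$ for every permutation $\bi$ of $\bj$. The defining relations of $L$ have coefficients in $\mathbb Q(q+q^{-1})$, so the $\epsilon_{\bi}$ are real rational functions of $\cos\pi\gamma$. Thus $\bI_\nu(P)$ is the integral of $\Phi\,\dd t$ over a real linear combination of ordered simplices, and this chain does not depend on $\lambda$.

The substitution $t_a=x_1\cdots x_a$ gives
\begin{equation}\label{cube}
J_{\bi}(P)=\int_{[0,1]^k}h_{\bi}(x)\prod_{a=1}^k x_a^{(P,\beta_a)+\gamma(\beta_a,\beta_a)/2-1}\,\dd x,\qquad \beta_a=\alpha_{i_a}+\dots+\alpha_{i_k},
\end{equation}
where
\[
h_{\bi}(x)=\prod_a(1-x_1\cdots x_a)^{-\gamma(\mu,\alpha_{i_a})}\prod_{a<b}(1-x_{a+1}\cdots x_b)^{\gamma(\alpha_{i_a},\alpha_{i_b})}\le\prod_a(1-x_a)^{-C\gamma}.
\]
The constant $C$ depends only on $\mathfrak g$ and $\mu$. We draw three conclusions from~\eqref{cube}.

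First, $\bI(P)$ converges absolutely and is holomorphic in the open convex set
\[
\mathcal T=\{P:\ \re(P,\beta)>-\gamma(\beta,\beta)/2\ \text{ for every nonempty sum $\beta$ of simple roots}\},
\]
where repetitions in $\beta$ are allowed. It is bounded on the closed subset $\mathcal D=\{P:\re P_i\ge0\text{ for all }i\}$.

Second, let $P^0$ be real with all $P^0_i>0$, and let $k$ be the height of $\mu-\nu$. Bounding~\eqref{cube} by a product of beta integrals, we get
\begin{equation}\label{decay}
\bI_\nu(RP^0)=O\big(R^{-k(1-C\gamma)}\big),\qquad R\to+\infty .
\end{equation}

Third, let $P_j$, $j\ne i$, be large and real, and let $P_i\downarrow-\gamma_i$. The only exponent in~\eqref{cube} that can tend to $-1$ is that of $x_k$, and it does so when $i_k=i$. Setting $x_k=0$ in the remaining factors gives the integrand of the shorter word with $P$ replaced by $P+\gamma\alpha_i$. Hence
\begin{equation}\label{pole}
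\lim_{P_i\downarrow-\gamma_i}(P_i+\gamma_i)\,\bI_\nu(P)=F_i\,\bI_{\nu+\alpha_i}(P+\gamma\alpha_i)\big|_{P_i=-\gamma_i}.
\end{equation}

\subsection{Wave functions for one colour}\label{sec:wave}

Here the coupling is denoted by $g$; later it will be one of the $\gamma_i$. We put $\zeta=e^{\pi\ii g}$ and use $U_\zeta(\mathfrak{sl}_2)$ with the coproduct
\[
\Delta E=E\otimes K+1\otimes E,\qquad \Delta F=F\otimes1+K^{-1}\otimes F,\qquad \Delta K=K\otimes K .
\]
Let $V$ be the two-dimensional module with highest vector $e$, so that $Ke=\zeta e$.

Take $m$ sites $z_1\ge\dots\ge z_m>0$, where $mg<1$, and points $t_1>\dots>t_k>0$. We define a vector $u(t,z)\in V^{\otimes m}$ by moving down the real axis from $+\infty$, starting with the vector $1$ of the trivial module. On passing a site we replace the current vector $u$ by $e\otimes u$. On passing a point $t_a$ we apply $F$. In particular $u(t,z)=0$ if $t_1>z_1$. The wave function is
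\begin{equation}\label{defPsi}
\Psi_m(z|p)=\sum_{k=0}^m\int_{t_1>\dots>t_k>0}u(t,z)\,\Omega\,\dd t,\qquad
\Omega=\prod_a t_a^{p+g-1}\prod_{a,j}|t_a-z_j|^{-g}\prod_{a<b}|t_a-t_b|^{2g},
\end{equation}
and $\Psi_0=1$. The integrals converge for $\re p>-g$. Since $mg<1$, the integrands are uniformly integrable, and $\Psi_m$ remains continuous when sites collide.

For distinct sites, with $\theta_j=z_j\partial/\partial z_j$, every component of $\Psi_m$ satisfies
\begin{equation}\label{pde}
H_j(p)\psi=0,\qquad H_j(p)=\theta_j(\theta_j-p)+g\sum_{l\ne j}\frac{z_j}{z_j-z_l}(\theta_j-\theta_l),\qquad j=1,\dots,m.
\end{equation}
To prove this we write out the components. By the coproduct formula, each $F$ lowers one site $j$ and acts by $K^{-1}$ on the sites $l>j$ that have already been passed. No site can be lowered twice. Let $\Lambda$ be the set of lowered sites, and label each variable by the site that it lowers. The corresponding component is
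\[
\int\prod_{j\in\Lambda}\Big(\dd t_j\,t_j^{p+g-1}\prod_{l\le j}(z_l-t_j)^{-g}\prod_{l>j}(t_j-z_l+\ii0)^{-g}\prod_{l\in\Lambda,\ l>j}(t_j-t_l+\ii0)^{2g}\Big),
\]
where $0<t_j<z_j$. Indeed, in both descriptions a pair $l>j$ gives the phase $\zeta^{-1}$ if $z_l>t_j$, and a further phase $\zeta^2$ if $l\in\Lambda$ and $t_l>t_j$.

Lift the integration segments to nested arcs in the upper half-plane that meet only at $0$. Then replace the arc ending at $z_j$ by a loop from $0$ around $z_j$ and back. This multiplies the integral by a nonzero constant. The contours now avoid the sites, so the component is analytic in $z$ and $p$ and can be differentiated under the integral sign. Partial fractions give, for any branch of $\Omega$,
\[
H_j(p)\,\Omega=-gz_j\sum_a\frac{\partial}{\partial t_a}\Big(\frac{t_a}{t_a-z_j}\,\Omega\Big).
\]
The boundary terms at $t_a=0$ vanish because $\re p>-g$. This proves~\eqref{pde}.

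Next we remove the last site. Put $z'=(z_1,\dots,z_{m-1})$ and $Z'=z_1\cdots z_{m-1}$. Then
\begin{align}
\lim_{z_m\to0}\Psi_m(z|p)&=e\otimes\Psi_{m-1}(z'|p-g), && \re p>0,\label{lim1}\\
\lim_{z_m\to0}z_m^{-p}\,\Psi_m(z|p)&=Z'^{-g}X(p)\Psi_{m-1}(z'|p+g), && -g<\re p<0,\label{lim2}
\end{align}
where, with $B$ the Euler beta function,
\[
X(p)u=B(p+g,1-g)\,F(e\otimes u)+B(-p,1-g)\,e\otimes Fu .
\]
For~\eqref{lim1} it is enough to note that $t^{p+g-1}|t-z_m|^{-g}$ tends to $t^{p-1}$ in $L^1$ near the origin and uniformly away from it.

For~\eqref{lim2} we single out the smallest variable $t_k$. Since $(t_a-t_k)^{2g}\le t_a^{2g}$, the weight of every other variable near the origin is bounded by a multiple of $t^{\re p+3g-1}|t-z_m|^{-g}$, which converges in $L^1$. The term $k=0$ and the region $t_k>z_{m-1}/2$ therefore contribute $O(z_m^{-\re p})$, which tends to zero. In the remaining region put $t_k=z_m\tau$. The variable $\tau$ has the weight $\tau^{p+g-1}|\tau-1|^{-g}$, which is integrable on $(0,\infty)$, so we may pass to the limit under the integral. The factors $|t_k-z_j|^{-g}$ with $j<m$ give $Z'^{-g}$, and the other variables give $\Psi_{m-1}(z'|p+g)$. The ranges $\tau<1$ and $\tau>1$ give the two terms of $X(p)$.

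\section{Transition matrix}\label{sec:transition}

Let $Z=z_1\cdots z_m$. Since $H_j(p)\,Z^p=Z^pH_j(-p)$, the components of $Z^p\Psi_m(z|-p)$ form a second family of solutions of~\eqref{pde}. We now express one family through the other.

For integers $s,r\ge0$ define
\begin{equation}\label{defS}
\Pi^g_{s,r}(p)=\prod_{j=1}^s\frac{\Gamma(p+jg)}{\Gamma(1+p+(j-1-r)g)},\qquad
c^g_{s,r}=\prod_{j=1}^s\frac{\Gamma(jg)\,\Gamma(1-(r+j)g)}{\Gamma(g)},
\end{equation}
and $S^g_{s,r}(p)=c^g_{s,r}\Pi^g_{s,r}(p)$. The index $g$ is omitted when it is clear. On a finite-dimensional module we define an operator $\RR(p)$ by
\begin{equation}\label{defR}
\RR(p)F^su=b_{s,r}(p)F^ru,\qquad b_{s,r}(p)=\frac{S_{r,s}(-p)}{S_{s,r}(p)},
\end{equation}
for every $u$ with $Eu=0$ and $Ku=\zeta^{s+r}u$. It commutes with all module homomorphisms, its poles are real, and $\RR(-p)\RR(p)=1$. In Appendix~\ref{app} we verify the exchange relation
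\begin{equation}\label{exchange}
X(-p)\,\RR(p-g)\,u=\RR(p)(e\otimes u),
\end{equation}
where $u$ is any vector of a finite-dimensional module.

We claim that $\RR(p)$ is the transition matrix for a chain of any length:
\begin{equation}\label{transition}
\Psi_m(z|-p)=Z^{-p}\,\RR(p)\,\Psi_m(z|p),\qquad |\re p|<g .
\end{equation}
By continuity it suffices to consider distinct sites and $p\notin\mathbb R$.

We first show that a solution $\psi$ of~\eqref{pde} is determined by two coefficients at $z_m=0$. Write $\theta_\Lambda=\prod_{j\in\Lambda}\theta_j$. The equations express each $\theta_j^2\psi$ through first derivatives. By induction on the order, every monomial in the $\theta_j$ applied to $\psi$ is a linear combination of the $\theta_\Lambda\psi$, $\Lambda\subset\{1,\dots,m\}$. The coefficients are polynomials in $p$ and the ratios $z_j/(z_j-z_l)$. Let $Y$ be the vector with entries $\theta_\Lambda\psi$, $\Lambda\subset\{1,\dots,m-1\}$. Applying these $\theta_\Lambda$ to the equation with $j=m$, we get
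\[
\theta_m(\theta_m-p)Y=z_m\big(A_0Y+A_1\theta_mY\big),
\]
where the matrices $A_0$, $A_1$ are holomorphic for $|z_m|<z_{m-1}$. For fixed $z'$ this is an ordinary differential equation with a regular singular point and exponents $0$ and $p$. As $p\notin\mathbb Z$,
\[
Y=\sum_{n\ge0}\big(Y_nz_m^n+\widetilde Y_nz_m^{p+n}\big),
\]
and all coefficients are determined linearly by $Y_0$ and $\widetilde Y_0$. If $\psi$ is analytic in $z'$ and $p$, so are $Y_0$ and $\widetilde Y_0$, and the series converge locally uniformly in these parameters. Let $f$ and $\tilde f$ be the coefficients of $z_m^0$ and $z_m^p$ in $\psi$ itself. The entries of $Y_0$ and $\widetilde Y_0$ are then $\theta_\Lambda f$ and $\theta_\Lambda\tilde f$. Hence $\psi=0$ if $f$ and $\tilde f$ vanish identically.

We now prove~\eqref{transition} by induction on $m$, the case $m=0$ being trivial. The difference
\[
D(z|p)=\Psi_m(z|p)-Z^p\,\RR(-p)\Psi_m(z|-p)
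\]
solves~\eqref{pde}. Let $f(z'|p)$ and $\tilde f(z'|p)$ be its two coefficients. For $0<\re p<g$ the first of them is the limit of $D$ as $z_m\to0$, so~\eqref{lim1} and~\eqref{lim2} give
\[
f(z'|p)=e\otimes\Psi_{m-1}(z'|p-g)-Z'^{\,p-g}\,\RR(-p)X(-p)\Psi_{m-1}(z'|g-p).
\]
By the induction hypothesis, $Z'^{\,p-g}\Psi_{m-1}(z'|g-p)=\RR(p-g)\Psi_{m-1}(z'|p-g)$. The exchange relation~\eqref{exchange} now gives $f=0$. By analyticity, $f=0$ for all non-real $p$ in the strip $|\re p|<g$. Finally, $D(z|p)=-Z^p\,\RR(-p)D(z|-p)$, whence
\[
\tilde f(z'|p)=-Z'^{\,p}\,\RR(-p)f(z'|-p)=0 .
\]
Therefore $D=0$, which is~\eqref{transition}.

\section{Integral identities}\label{sec:identities}

We insert~\eqref{transition} into the integral~\eqref{defI}. Choose a colour $i$. Fix the variables of all other colours, $1>y_1>\dots>y_l>0$, together with their colours $j_1,\dots,j_l$. Put $y_0=1$, $m_0=\mu_i$ and $m_a=-\langle\alpha_{j_a},\alpha_i^\vee\rangle$. Let $z$ be the list in which each $y_a$ is repeated $m_a$ times, and let $m=\sum_am_a$. The factors of $\Phi$ that contain variables of colour $i$ are exactly $\Omega$, with $g=\gamma_i$ and $p=P_i$.

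Let $V_n\subset V^{\otimes n}$ be the submodule generated by $e^{\otimes n}$. There is a $U_i$-homomorphism $V_{m_0}\to L$ with $e^{\otimes m_0}\mapsto v$. By Appendix~\ref{app} there are also $U_i$-homomorphisms $V_{m_a}\otimes L\to L$ with $e^{\otimes m_a}\otimes u\mapsto F_{j_a}u$. Their composition
\[
\varpi\colon\ V_{m_l}\otimes\dots\otimes V_{m_0}\to L
\]
sends $u(t,z)$ to $F_{\bi}v$, where $\bi$ is the word formed by the colours of all the variables. So summation and integration over the variables of colour $i$ produce $\varpi\Psi_m(z|P_i)$.

The simple reflection $s_i$ replaces $P_i$ by $-P_i$ and $P_{j_a}$ by $P_{j_a}+m_aP_i$. The second change multiplies the integrand by $Z^{P_i}$, which cancels the factor $Z^{-P_i}$ in~\eqref{transition}. Integrating over the $y_a$ and summing over their colours, we obtain
\begin{equation}\label{weyl}
\bI(s_iP)=\RR_i(P_i)\,\bI(P),\qquad P\in\mathcal T\cap s_i\mathcal T .
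\end{equation}
Here $\RR_i$ is the operator~\eqref{defR} for the action of $U_i$ on $L$. This relation holds for all weights, whatever their multiplicity.

From now on $\dim L[\nu]=1$. For a root $\alpha$ let
\[
n_\alpha=n_\alpha(\nu)=\max\{n\ge0:\ L[\nu+n\alpha]\ne0\},
\]
so that $n_{-\alpha}-n_\alpha=\langle\nu,\alpha^\vee\rangle$. We need the identity
\begin{equation}\label{count}
\sum_{\alpha>0}n_\alpha=k,
\end{equation}
where $k$ is the height of $\mu-\nu$. It is a form of the Carrell--Peterson count for rationally smooth points~\cite{Carrell}, and it can be derived as follows.

Under $\nu\mapsto s_i\nu$ both sides of~\eqref{count} increase by $\langle\nu,\alpha_i^\vee\rangle$, so we may take $\nu$ dominant. Let $W$ be the Weyl group and $\rho$ the half-sum of the positive roots. Define polynomials $\mathcal K_\eta(x)$ by
\[
\sum_\eta\mathcal K_\eta(x)e^\eta=\sum_{w\in W}(-1)^{\ell(w)}e^{w(\mu+\rho)-\rho}\prod_{\alpha>0}\frac1{1-xe^{-\alpha}} .
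\]
By Weyl's character formula, $\mathcal K_\eta(1)=\dim L[\eta]$. The leading term of $\mathcal K_\nu$ is $x^k$; it comes from $w=1$ and the simple roots. For dominant $\nu$ the coefficients of $\mathcal K_\nu$ are non-negative integers~\cite{Kato,Lusztig}. Hence $\mathcal K_\nu(x)=x^k$, and differentiation of the generating function at $x=1$ gives
\[
k=\sum_{\alpha>0}\sum_{j\ge1}\dim L[\nu+j\alpha].
\]
As $\nu$ is dominant, $\dim L[\nu+j\alpha]\le\dim L[\nu]=1$ for $\alpha>0$, and~\eqref{count} follows.

Consider the product
\[
\Pi_\nu(P)=\prod_{\alpha>0}\Pi^{\gamma_\alpha}_{n_\alpha,n_{-\alpha}}(P_\alpha).
\]
By Stirling's formula, the factor of a root $\alpha$ behaves as $P_\alpha^{-e_\alpha(\nu)}$ when $P_\alpha\to\infty$ in the right half-plane, where
\[
e_\alpha(\nu)=n_\alpha\big(1-(n_{-\alpha}+1)\gamma_\alpha\big)\le n_\alpha .
\]
The function $G_\nu(P)=\bI_\nu(P)/\Pi_\nu(P)$ is holomorphic in $\mathcal T$ and has at most polynomial growth on $\mathcal D$. We show that it is constant.

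Put $s=n_{\alpha_i}$ and $r=n_{-\alpha_i}$. A nonzero vector $u\in L[\nu+s\alpha_i]$ generates an irreducible $U_i$-module of highest weight $s+r$, and $F_i^su$ spans $L[\nu]$. The reflection $s_i$ permutes the positive roots other than $\alpha_i$, and $n_{s_i\alpha}(s_i\nu)=n_\alpha(\nu)$. Therefore
\[
\frac{\Pi_{s_i\nu}(s_iP)}{\Pi_\nu(P)}=\frac{\Pi^{\gamma_i}_{r,s}(-P_i)}{\Pi^{\gamma_i}_{s,r}(P_i)} .
\]
This is the whole dependence of $b_{s,r}$ on $P_i$. Equation~\eqref{weyl} thus becomes
\begin{equation}\label{weylG}
G_{s_i\nu}(s_iP)=T_i\,G_\nu(P),\qquad T_i\colon\ F_i^su\mapsto\frac{c^{\gamma_i}_{r,s}}{c^{\gamma_i}_{s,r}}\,F_i^ru,
\end{equation}
with an isomorphism $T_i$ that does not depend on $P$.

It follows that for each $w\in W$ the function $G_{w\nu}(wP)$ coincides with $G_\nu(P)$ near $P=0$, up to a constant isomorphism. This continues $G_\nu$ to $w^{-1}\mathcal T$. These sets are convex and contain a neighbourhood of $0$, so the continuations agree on their intersections. The sets $w^{-1}\mathcal D$ cover $\mathfrak h^*$. Hence $G_\nu$ is an entire function of polynomial growth, that is, a polynomial. By~\eqref{decay} and~\eqref{count}, $G_\nu(RP^0)=O(R^{kC\gamma})$ for all $P^0$ in an open real cone. Since $kC\gamma<1$, the polynomial is a constant vector $\bc_\nu\in L[\nu]$.

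It remains to find this vector. Clearly $\bc_\mu=v$. If $\nu\ne\mu$, choose any $i$ with $s=n_{\alpha_i}\ge1$, and let $r=n_{-\alpha_i}$. If $s>r$, the weight $s_i\nu$ is higher than $\nu$, and~\eqref{weylG} gives
\begin{equation}\label{rec1}
\bc_\nu=\frac{c^{\gamma_i}_{s,r}}{c^{\gamma_i}_{r,s}}\,F_i^{s-r}\bc_{s_i\nu},\qquad s>r .
\end{equation}
If $s\le r$, the map $F_i\colon L[\nu+\alpha_i]\to L[\nu]$ is injective. So $\nu+\alpha_i$ also has multiplicity one, and we can substitute the product form into both sides of~\eqref{pole}. The factors of the root $\alpha_i$ give
\[
\frac{\Pi_{s-1,r+1}(g)}{\lim_{p\to-g}(p+g)\Pi_{s,r}(p)}=\frac{\Gamma(sg)\,\Gamma(1-(r+1)g)}{\Gamma(g)},\qquad g=\gamma_i .
\]
In the other factors set $P_j=R$ for all $j\ne i$ and let $R\to\infty$. Then $P_\alpha\sim R\,h_i(\alpha)$, where $h_i(\alpha)$ is the sum of the coefficients of the simple roots other than $\alpha_i$ in $\alpha$. By induction on $k$ we have $F_i\bc_{\nu+\alpha_i}\ne0$, and $\bc_\nu$ does not depend on $R$. So the powers of $R$ must cancel, and we get
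\begin{equation}\label{rec2}
\bc_\nu=\frac{\Gamma(s\gamma_i)\,\Gamma(1-(r+1)\gamma_i)}{\Gamma(\gamma_i)}\prod_{\alpha>0,\ \alpha\ne\alpha_i}h_i(\alpha)^{e_\alpha(\nu)-e_\alpha(\nu+\alpha_i)}\;F_i\,\bc_{\nu+\alpha_i},\qquad s\le r .
\end{equation}
Each of the two steps lowers $k$. We have proved the following statement.

\medskip\noindent\textbf{Theorem.} \emph{Let $\mathfrak g$ be a simple Lie algebra, $\mu$ a dominant integral weight, and $\nu$ a weight of multiplicity one in $L$. For small $\gamma>0$ and $P\in\mathcal T$,}
\begin{multline}\label{main}
\sum_{\bi}F_{\bi}v\int\limits_{1>t_1>\dots>t_k>0}\prod_{a=1}^kt_a^{P_{i_a}+\gamma_{i_a}-1}(1-t_a)^{-\gamma(\mu,\alpha_{i_a})}\prod_{a<b}(t_a-t_b)^{\gamma(\alpha_{i_a},\alpha_{i_b})}\,\dd t\\
=\prod_{\alpha>0}\prod_{j=1}^{n_\alpha}\frac{\Gamma(P_\alpha+j\gamma_\alpha)}{\Gamma\big(1+P_\alpha+(j-1-n_{-\alpha})\gamma_\alpha\big)}\;\bc_\nu .
\end{multline}
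\emph{The sum runs over the words with $\alpha_{i_1}+\dots+\alpha_{i_k}=\mu-\nu$. The vector $\bc_\nu$ is a nonzero monomial $F_{\bj}v$ multiplied by a finite product of $\Gamma$-functions and powers of integers. It is given by $\bc_\mu=v$, \eqref{rec1} and~\eqref{rec2}.}
\medskip

The theorem extends to non-integral $\mu$. Fix a set $\mathcal J$ of simple roots and integers $\mu_j\ge0$ for $j\in\mathcal J$, and let the other $\mu_j$ be complex. Replace $L$ by the generalized Verma module $U^-/\sum_{j\in\mathcal J}U^-F_j^{\mu_j+1}$. Fix $\beta=\mu-\nu$ such that the component of degree $\beta$ is one-dimensional. When the free $\mu_j$ are large integers, all components of degree at most $\beta$ agree with those of the finite-dimensional module. The coefficients $\epsilon_{\bi}$, the numbers $n_\alpha$ with $\alpha>0$, and the sequence of steps~\eqref{rec1}, \eqref{rec2} then do not depend on the free $\mu_j$. The numbers $n_{-\alpha}=n_\alpha+\langle\nu,\alpha^\vee\rangle$ are affine functions of them.

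Take $P$ in the interior of $\mathcal D$ and clear the denominators of the $\epsilon_{\bi}$. Both sides of~\eqref{main} become analytic functions of the independent variables $\gamma$ and $\gamma\mu_j$, $j\notin\mathcal J$, near the origin. They agree along a Zariski dense set of rays, so their Taylor series coincide. Hence~\eqref{main} holds for generalized Verma modules as well. For $\mathfrak{sl}_2$ with $\mathcal J=\varnothing$ it is Selberg's formula, whose right-hand side is $S^\gamma_{k,\mu_1-k}(P_1)$. For $\mathfrak{sl}_n$ with $\mu$ proportional to the first fundamental weight it gives the integrals of~\cite{TV3,W1}.

We finish with some explicit cases. Every extremal weight $\nu=w\mu$ has multiplicity one, and only the step~\eqref{rec1} with $r=0$ is needed. Let $w=s_{i_l}\cdots s_{i_1}$ be reduced, and put $d_a=\langle s_{i_{a-1}}\cdots s_{i_1}\mu,\alpha_{i_a}^\vee\rangle$. Then
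\begin{equation}\label{extremal}
\bI_{w\mu}(P)=\prod_{\alpha>0}S^{\gamma_\alpha}_{n_\alpha,0}(P_\alpha)\;F_{i_l}^{d_l}\cdots F_{i_1}^{d_1}v,\qquad n_\alpha=\max\big(0,-\langle w\mu,\alpha^\vee\rangle\big).
\end{equation}
The integral is thus a product of ordinary Selberg integrals labelled by roots. For the lowest weight of the adjoint representation of $E_8$, it is a $58$-fold integral, equal to the product of $56$ beta integrals and one double Selberg integral. For the lowest weight of the adjoint representation of $\mathfrak{sl}_3$, formula~\eqref{extremal} reads
\[
J_{1221}+J_{2112}+\frac{J_{1212}+J_{2121}}{2\cos\pi\gamma}=S^\gamma_{1,0}(P_1)\,S^\gamma_{1,0}(P_2)\,S^\gamma_{2,0}(P_1+P_2).
\]

The zero weight of the seven-dimensional representation of $G_2$ is not extremal. Only one word contributes, and~\eqref{main} becomes
\begin{multline*}
\int\limits_{1>x>u>y>0}\frac{(xy)^{a-1}u^{b-1}(x-y)^{2\gamma}\,\dd x\,\dd u\,\dd y}{\big[(1-x)(1-y)\big]^{\gamma}\big[(x-u)(u-y)\big]^{3\gamma}}\\
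=\frac{\Gamma(1-\gamma)\Gamma(1-2\gamma)\Gamma(1-3\gamma)\,\Gamma(a)\Gamma(a+b-3\gamma)\Gamma(2a+b-4\gamma)}{\Gamma(1+a-2\gamma)\Gamma(1+a+b-5\gamma)\Gamma(1+2a+b-6\gamma)} .
\end{multline*}
At $b=1$ this can be checked independently. The integral over $u$ is then a beta integral and leaves a double Selberg integral, and the two answers agree by the duplication formula.

\section{Summary}\label{sec:summary}

We have evaluated the Selberg integral attached to any simple Lie algebra and any weight of multiplicity one in a finite-dimensional irreducible module or a generalized Verma module. This proves the Mukhin--Varchenko conjecture for the tensor product of such a module with a generic Verma module. The main step is the transition formula~\eqref{transition} between two families of wave functions. It implies the Weyl covariance~\eqref{weyl}, and Liouville's theorem then determines the integral.

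Formula~\eqref{main} holds for special $\lambda$ too, but it does not cover the whole conjecture. If both highest weights are special, the space of singular vectors can be one-dimensional although the relevant weight spaces of both modules are larger. We have not evaluated the integral in that situation. Nor have we treated infinite-dimensional irreducible modules other than generalized Verma modules. Relation~\eqref{weyl} holds for any weight multiplicity and may be useful for the first of these problems.

\appendix
\section{Calculations with \texorpdfstring{$U_\zeta(\mathfrak{sl}_2)$}{the quantum sl(2)}}\label{app}

We write $[n]=\sin(\pi ng)/\sin(\pi g)$.

\medskip\noindent$\bullet$ \emph{Clebsch--Gordan rule.} Let $u_0$ be a highest vector of weight $n$, and let $u_s=F^su_0$, so that $Eu_s=[s][n+1-s]u_{s-1}$. The vectors
\[
w^+=e\otimes u_0,\qquad w^-=\zeta^ne\otimes u_1-[n]\,Fe\otimes u_0
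\]
are highest vectors of weights $n+1$ and $n-1$; for $n=0$ the second one is zero. Put $w^\pm_s=F^sw^\pm$. The coproduct gives
\[
w_s^+=\zeta^{-s}e\otimes u_s+[s]\,Fe\otimes u_{s-1},\qquad
w_{s-1}^-=\zeta^{n+1-s}e\otimes u_s-[n+1-s]\,Fe\otimes u_{s-1},
\]
and therefore
\begin{equation}\label{CG}
[n+1]\,e\otimes u_s=[n+1-s]\,w^+_s+[s]\,w^-_{s-1}.
\end{equation}

\noindent$\bullet$ \emph{Exchange relation.} It is enough to check~\eqref{exchange} for $u=u_s$. Put $r=n-s$ and $N=\Gamma(1-g)\Gamma(p)\Gamma(g-p)/\pi$. By the reflection formula for the $\Gamma$-function,
\[
X(-p)u=N\big(\sin(\pi p)\,F(e\otimes u)+\sin(\pi(g-p))\,e\otimes Fu\big).
\]
Using~\eqref{CG} and the identity $[s+1]\sin(\pi p)+[s]\sin(\pi(g-p))=\sin(\pi(p+sg))$, we find
\begin{align*}
[n+1]\,X(-p)u_r&=N\sin(\pi(p+sg))\,w^+_{r+1}+N\sin(\pi((r+1)g-p))\,w^-_r,\\
[n+1]\,\RR(p)(e\otimes u_s)&=[r+1]\,b_{s,r+1}(p)\,w^+_{r+1}+[s]\,b_{s-1,r}(p)\,w^-_r .
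\end{align*}
For $s=0$ the terms with $w^-_r$ vanish. Since $\RR(p-g)u_s=b_{s,r}(p-g)u_r$, it remains to prove that
\begin{align}
[r+1]\,b_{s,r+1}(p)&=N\sin(\pi(p+sg))\,b_{s,r}(p-g),\label{b1}\\
[s]\,b_{s-1,r}(p)&=N\sin(\pi((r+1)g-p))\,b_{s,r}(p-g),\qquad s\ge1.\label{b2}
\end{align}
Definition~\eqref{defS} gives
\begin{align*}
\frac{S_{r+1,s}(-p)}{S_{r,s}(g-p)}&=\frac{\Gamma((r+1)g)\,\Gamma(1-(n+1)g)\,\Gamma(g-p)}{\Gamma(g)\,\Gamma(1-p-sg)},\\
\frac{S_{s,r}(p-g)}{S_{s,r+1}(p)}&=\frac{\Gamma(1-(r+1)g)\,\Gamma(p)}{\Gamma(1-(n+1)g)\,\Gamma(p+sg)} .
\end{align*}
The product of these two ratios is $b_{s,r+1}(p)/b_{s,r}(p-g)$, and the reflection formula turns it into~\eqref{b1}. Relation~\eqref{b2} is~\eqref{b1} with $(s,r,p)$ replaced by $(r,s-1,g-p)$, because $b_{s,r}(p)b_{r,s}(-p)=1$ and $N$ is unchanged under $p\mapsto g-p$.

\medskip\noindent$\bullet$ \emph{Other colours.} Let $j\ne i$, $n=-\langle\alpha_j,\alpha_i^\vee\rangle$ and $g=\gamma_i$. Define
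\[
f_0=F_j,\qquad f_{s+1}=F_if_s-\zeta^{2s-n}f_sF_i .
\]
By the $q$-binomial theorem, $f_{n+1}=0$ is the quantum Serre relation. So the rule $(F^se^{\otimes n})\otimes u\mapsto f_su$ defines a linear map $V_n\otimes L\to L$. By construction it intertwines the actions of $F_i$ and $K_i$. It intertwines the action of $E_i$ on the subspace $e^{\otimes n}\otimes L$, because $[E_i,F_j]=0$. This subspace generates $V_n\otimes L$ under $F_i$, and $[E_i,F_i]$ is a function of $K_i$. Hence the map is a $U_i$-homomorphism.

\end{document}
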